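# Random hyperbolic 3-manifolds contain no totally geodesic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random mapping torus or random Heegaard splitting contains no immersed totally geodesic surface. We also bound the number and total area of such surfaces in a non-arithmetic hyperbolic 3-manifold in terms of its volume alone, and we count them exactly in all but finitely many Dehn fillings of a cusp. The proofs apply to families whose trace fields are unknown.

## 1. Introduction

Hyperbolic 3-manifolds are orientable and of finite volume unless stated otherwise. A *geodesic surface* is the image of a complete, connected, immersed totally geodesic surface of finite area.

Manifolds containing a geodesic surface have long been expected to be special (see, for example, [DeB]). We prove this in the two standard models of random 3-manifolds [DT].

**Theorem A.** Let Σ be a closed orientable surface of genus at least 2. Let $w_n$ be the random walk on Mod(Σ) driven by a symmetric probability measure with finite generating support. With probability tending to 1, each of the following is hyperbolic and contains no geodesic surface:

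- (a) the mapping torus of $w_n$;
- (b) the Heegaard splitting with gluing map $w_n$.

In particular, these manifolds are not commensurable with reflection orbifolds, and by [Ra] every geodesic plane in them is dense.

**Theorem B.** For every $V$ there is $B(V)$ such that the geodesic surfaces of any non-arithmetic hyperbolic 3-manifold of volume at most $V$ have total area at most $B(V)$. In particular, there are at most $B(V)/2\pi$ of them.

Now fix a cusp of a hyperbolic 3-manifold $M$. Let $\mathcal C$ be the irreducible curve of $\mathrm{SL}_2(\mathbb C)$-characters through the complete structure along which the other cusps stay parabolic. Call a geodesic surface *rigid* if all traces of its group are constant on $\mathcal C$.

**Theorem C.** The manifold $M$ has finitely many rigid surfaces, say $k$. All but finitely many Dehn fillings of the chosen cusp contain exactly $k$ geodesic surfaces.

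**Corollary D.**

1. If $M$ is the figure-eight knot complement, or is one-cusped with no closed geodesic surface, then all but finitely many fillings of $M$ contain no geodesic surface.
2. All but finitely many twist knot complements contain exactly one geodesic surface.

None of these results is effective.

### Previous results

Bader–Fisher–Miller–Stover [BFMS], and Margulis–Mohammadi [MM] in the closed case, proved that each non-arithmetic manifold has finitely many geodesic surfaces. Miller [Mi] recently proved an analogue for convex cocompact manifolds with Fuchsian ends. These theorems concern one manifold at a time. Lindenstrauss–Mohammadi [LM] gave a quantitative bound for hybrid manifolds, which depends on more than the volume.

Random Heegaard splittings are non-arithmetic [FSV], so they have finitely many geodesic surfaces. They also have no *embedded* incompressible surface of bounded genus [Mah]. To my knowledge these were the best results towards Theorem A. (The similarly titled arXiv:2404.01581 concerns generic Riemannian metrics.)

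The known criteria for excluding or counting immersed surfaces need specific information on the trace field [MR, §5.3], [Cal], [LP1], [LP2]. Reid conjectured the uniqueness in Corollary D(2) for all twist knots with $j\ge3$ half-twists. Le and Palmer [LP1] proved it for odd prime $j$ and for odd $j\le 99$.

### Method

A geodesic surface forces traces to be real, an algebraic relation that also appears in [LP1]. We use the relation in matrix form. If $\gamma\in g\,\mathrm{SL}_2(\mathbb R)g^{-1}$, then
$$\bar\gamma=s\gamma s^{-1},\qquad s=\bar g g^{-1}.\tag{1}$$
This identity can be read at every place of the field. We use Breuillard's height gap to find a place at which (1) cannot hold for an equidistributed family of planes.

Section 3 adapts the superrigidity strategy of [BFMS] and [MM] to infinite covolume and to fields that are not locally compact. The degeneration in Section 4 is in the spirit of Morgan and Shalen. The height gap was applied to arithmetic manifolds by Frączyk, Hurtado and Raimbault, and unlikely intersections were applied to Dehn filling by Jeon.

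## 2. Preliminaries

Let $G=\mathrm{PSL}_2(\mathbb C)$ and $H=\mathrm{PSL}_2(\mathbb R)$. Let $A<H$ be the diagonal group, and let $r_\theta\in G$ be $z\mapsto e^{i\theta}z$. For $g\in G$ put $g^+=g(\infty)$, $g^-=g(0)$ and $C_g=g(\mathbb R\cup\infty)\subset S^2$. Cosets $gH$ correspond to oriented geodesic planes in $\mathbb H^3$. Lattices are torsion-free, except in Lemma 6.1.

We use Ratner's theorems [Ra] in the following form. If Γ is a lattice, every $H$-orbit in $\Gamma\backslash G$ is dense or has finite volume. The finite-volume orbits are countable in number and correspond to geodesic surfaces. Every ergodic $H$-invariant probability measure is Haar measure or is carried by one of these orbits.

A finite nonempty family of geodesic surfaces in $\Gamma\backslash\mathbb H^3$ determines a *surface set* $Y\subset G$, the locally finite union of the cosets $gH$ covering them. Let $m_Y$ be the sum of the Haar measures of these cosets. It is left Γ-invariant and right $H$-invariant, and $\mathrm{vol}(\Gamma\backslash Y)$ is a fixed multiple of the total area.

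Call a finitely generated, torsion-free, discrete group $\Lambda<G$ *recurrent* if $A$ acts conservatively on $\Lambda\backslash G$. Lattices are recurrent. So are fibre groups of closed hyperbolic surface bundles, because the geodesic flow on a $\mathbb Z$-cover of a closed hyperbolic manifold is conservative [Ree]. A recurrent group has limit set $S^2$.

**Lemma 2.1 (Mautner property).** Let Λ be recurrent, let $\mathcal N$ be a compact metric Λ-space, and let $L$ be $H$ or $G$. Give $Z=G\times\mathcal N$ a measure that projects to Haar measure and is invariant under Λ (acting diagonally) and $L$ (acting on the right of $G$). Let $f$ be an $A$-invariant measurable map from $Z$ to a separable metric space. Suppose $z\mapsto d(f(zl),f(z))$ is Λ-invariant for each $l\in L$. Then $f$ is $L$-invariant almost everywhere.

*Proof.* Let $u_t$ be a one-parameter unipotent subgroup of $L$ normalised by $A$. Such subgroups generate $L$. Put $D_t(z)=\min(1,d(f(zu_t),f(z)))$. For $\eta>0$ let
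$$R(z)=\sup\Big\{r:\ \int_{-r'}^{r'}D_t(z)\,dt\le\eta r'\ \text{ for all }0<r'\le r\Big\}.$$
By Fubini's theorem and Lebesgue differentiation, $R>0$ almost everywhere. The function $R$ is Λ-invariant, and a nontrivial $a\in A$ multiplies it by a constant different from 1.

The action of $a$ on $\Lambda\backslash Z$ is conservative, since it extends a conservative action with probability fibres. Hence $R=\infty$ almost everywhere. As η is arbitrary, $f$ is $u_t$-invariant for almost every $t$, and therefore for all $t$. ∎

Taking $\mathcal N$ to be a point shows that $A$ and $H$ are ergodic on $\Lambda\backslash G$. Hence Λ is ergodic on $S^2\times S^2$.

**Lemma 2.2.** Let $\iota_n:\Lambda\to\Gamma_n$ be homomorphisms to lattices, converging to the inclusion of Λ in $G$. Let $Y_n$ be surface sets for $\Gamma_n$. Suppose $Q\subset G$ is open and relatively compact, meets every $Y_n$, and satisfies $\Lambda QH=G$. Then a subsequence of $m_{Y_n}/m_{Y_n}(Q)$ converges to a nonzero Radon measure invariant under Λ and $H$.

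*Proof.* A compact set is covered by finitely many sets $\gamma Qh$, and hence by the corresponding sets $\iota_n(\gamma)Qh$ for large $n$. So the measures are locally bounded. Any limit is invariant and gives $\overline Q$ mass at least 1. ∎

## 3. Superrigidity over a valued field

Let $K$ be either $\mathbb C$ with its usual absolute value, or a complete separable non-archimedean field. For a finite-dimensional $K$-vector space $V$, let $\mathcal N(V)$ be the space of nonzero seminorms on $V$ up to scale. We require the seminorms to be ultrametric if $K$ is non-archimedean, and we normalise them to have maximum 1 on a fixed basis. Under pointwise convergence, $\mathcal N(V)$ is compact and metrisable.

In $\mathcal N(K^2)$, the seminorms with nonzero kernel form a copy of $\mathbb P^1(K)$. The norms form a space $W$ with the $\mathrm{PGL}_2(K)$-invariant metric $\log\sup(N/N')+\log\sup(N'/N)$. This metric is separable; in the ultrametric case, diagonalisable norms are dense. A subgroup of $\mathrm{SL}_2(K)$ with a bounded orbit in $W$ is bounded.

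**Proposition 3.1.** Let Λ be recurrent, and let $\alpha,\beta:\Lambda\to\mathrm{SL}_2(K)$ be representations such that:

- neither preserves a set of one or two points of $\mathbb P^1(K)$;
- at least one is unbounded;
- the functions $\mathrm{tr}^2\alpha$ and $\mathrm{tr}^2\beta$ are different;
- $G\times\mathcal N(K^2\otimes K^2)$ carries a measure that projects to Haar measure and is invariant under $H$ and under Λ, acting through $\alpha\otimes\beta$.

Then $K=\mathbb C$, and each of α, β is conjugate in $G$ to the inclusion or to its complex conjugate.

*Proof.* By symmetry, assume α is unbounded.

**Step 1: a boundary map.** There is no $A$-invariant, α-equivariant measurable map $G\to\mathrm{Prob}(W)$. Indeed, Lemma 2.1 with the Prokhorov metric would make it constant. A ball of measure greater than 1/2 would then meet all its translates, so α would be bounded.

The action of Λ on $S^2$ is amenable [Z, §4.3], so there is an equivariant map $\xi\mapsto\nu_\xi\in\mathrm{Prob}(\mathcal N(K^2))$. By the previous paragraph and ergodicity, $\nu_\xi$ is carried by $\mathbb P^1(K)$.

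A triple of distinct points of $\mathbb P^1(K)$ equivariantly determines a point of $W$. So, for the same reason, $\nu_{g^+}+\nu_{g^-}$ is almost surely supported on at most two points. If $\nu_\xi$ had two-point support, that support would be constant and invariant. Thus $\nu_\xi$ is the Dirac mass at a point $\phi_\alpha(\xi)$. Since α fixes no point, ergodicity gives
$$\phi_\alpha(\xi)\ne\phi_\alpha(\eta)\quad\text{for almost every }(\xi,\eta).\tag{2}$$
In particular, on almost every circle, $\phi_\alpha$ takes no value with positive probability.

**Step 2: circles map into hyperplanes.** Let $V$ be a representation of Λ with an invariant bilinear form. Suppose $G\times\mathcal N(V)$ carries an invariant measure as in the statement. Let $\Phi:S^2\to\mathbb P(V)$ be measurable and equivariant, with $\langle\Phi\xi,\Phi\xi\rangle=0$ and $\langle\Phi\xi,\Phi\eta\rangle\ne0$ almost everywhere. We claim that, for almost every $g$, the map Φ sends almost all of $C_g$ into a hyperplane.

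Define
$$f(g,N)=\frac{|\langle\Phi g^+,\Phi g^-\rangle|}{N(\Phi g^+)\,N(\Phi g^-)}\in(0,\infty].$$
This is independent of the choice of representing vectors and is $A$-invariant. Applying $\gamma\in\Lambda$ multiplies it by a positive factor depending only on γ and $N$. Give $(0,\infty]$ the metric $\min(1,|\log(x/y)|)$. Then Lemma 2.1 shows that $f$ is $H$-invariant.

So for almost every $(g,N)$, the ratio $|\langle\Phi\xi,\Phi\eta\rangle|/(N(\Phi\xi)N(\Phi\eta))$ equals $f(g,N)$ almost everywhere on $C_g\times C_g$. Suppose this constant is finite. Choose $p$ in the essential range of $\Phi|_{C_g}$ with $N(p)\neq0$. Since $\langle p,p\rangle=0$, pairs with $\Phi\xi,\Phi\eta$ near $p$ make the ratio arbitrarily small, which is a contradiction. So the constant is infinite, and $\Phi\xi\in\ker N$ for almost every $\xi\in C_g$. This proves the claim.

Suppose β were bounded. It would preserve a norm $\|\cdot\|$, and $N'(x)=\sup_{y\neq0}N(x\otimes y)/\|y\|$ would define an equivariant Borel map $\mathcal N(K^2\otimes K^2)\to\mathcal N(K^2)$. The claim, applied to $K^2$ with the form det and $\Phi=\phi_\alpha$, would contradict (2).

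So β is unbounded, and Step 1 gives a map $\phi_\beta$. Apply the claim to $\Phi=\phi_\alpha\otimes\phi_\beta$ and the form $\det\otimes\det$. For almost every $g$ we get a nonzero matrix $s$ with $\det(s\phi_\alpha(\xi),\phi_\beta(\xi))=0$ almost everywhere on $C_g$. By (2) for α and β, the matrix $s$ cannot have rank one. So there is a unique $s(g)\in\mathrm{PGL}_2(K)$ with
$$\phi_\beta=s(g)\circ\phi_\alpha\quad\text{almost everywhere on }C_g.$$
The map $s$ is measurable and $H$-invariant, and $s(\gamma g)=\beta(\gamma)s(g)\alpha(\gamma)^{-1}$.

**Step 3: rotating a circle.** The circles $C_g$ and $C_{gr_\theta}$ both pass through $g^\pm$. Hence, for almost every $g$, the element $s(g)^{-1}s(gr_\theta)$ fixes both points $\phi_\alpha(g^\pm)$. Its multiplier at $\phi_\alpha(g^-)$ is invariant under Λ and $A$, so it is a constant $\chi(\theta)\in K^\times$. The function χ is a measurable homomorphism on the circle group, so it is continuous.

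If χ were trivial, $s$ would be invariant under $H$ and all $r_\theta$. These generate $G$, so $s$ would be constant and $\mathrm{tr}^2\alpha=\mathrm{tr}^2\beta$. Thus χ is nontrivial and has finite kernel. Non-archimedean fields are totally disconnected, so $K=\mathbb C$.

**Step 4: the boundary maps are conformal or anticonformal.** Choose a typical point $\xi_0$. Conjugate Λ, α and β so that $\xi_0=\phi_\alpha(\xi_0)=\phi_\beta(\xi_0)=\infty$. On almost every line in $\mathbb C$, the map $s$ is then complex affine. By Step 3, its slopes on two typical lines meeting at angle θ have ratio $\chi(\theta)$.

Write $\Delta_p\phi(z)=\phi(z+p)-\phi(z)$. It follows that, for some constant $c\ne0$,
$$\Delta_p\phi_\beta(z)=c\,\chi(\arg p)\,\Delta_p\phi_\alpha(z)\quad\text{for almost every }(z,p).$$
Computing $\Delta_p\Delta_q\phi_\beta$ in both orders gives $\Delta_p\Delta_q\phi_\alpha=\Delta_p\Delta_q\phi_\beta=0$ almost everywhere. So both maps agree almost everywhere with nonconstant real affine maps.

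Write $\phi_\alpha(z)=\lambda z+\mu\bar z+\kappa$. If $\lambda\mu\ne0$, applying $\partial$ and $\bar\partial$ to $\phi_\alpha\circ\gamma=\alpha(\gamma)\circ\phi_\alpha$ gives $\gamma'=\overline{\gamma'}$. Then every $\gamma\in\Lambda$ has constant derivative and fixes ∞, which is impossible. So $\phi_\alpha$ is a Möbius or anti-Möbius map. The same argument applies to $\phi_\beta$. ∎

## 4. The trace condition in families

We use Breuillard's height gap [Br] in the following form. There are $N\in\mathbb N$ and $\varepsilon>0$ with this property: if a finite symmetric set $F\subset\mathrm{SL}_2(\overline{\mathbb Q})$ contains 1 and generates a group that is not virtually solvable, then some element of $F^N$ has an eigenvalue of logarithmic Weil height greater than ε.

**Theorem 4.1.** Let Λ be recurrent, and let $\iota_n:\Lambda\to\Gamma_n$ be homomorphisms to lattices, converging to the inclusion. Let $m_n$ be Radon measures on $G$, each carried by countably many cosets $gH$, converging to a Haar measure. Suppose that, in total variation,
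$$|\iota_n(\gamma)m_n-m_n|(Q)\to0,\qquad |m_nh-m_n|(Q)\to0\tag{3}$$
for every compact $Q$, every $\gamma\in\Lambda$, and every $h$ in a dense subset of $H$. Then $\iota_n$ is conjugate to the inclusion for all large $n$.

*Proof.* Suppose not. We pass to subsequences freely. Torsion-free Kleinian groups lift to $\mathrm{SL}_2(\mathbb C)$, so we may regard $\iota_n$ and its limit as taking values there. The traces of $\iota_n$ are algebraic, since $\Gamma_n$ is a lattice.

Choose a finite set $S\subset\Lambda$ such that every trace function on Λ is an integer polynomial in the traces of $S$. Irreducible representations are determined by their characters. So we may assume that, for some $\gamma_0\in S$, the numbers $t_n=\mathrm{tr}\,\iota_n(\gamma_0)$ are pairwise distinct. They converge to $t=\mathrm{tr}\,\gamma_0$.

**Step 1: choosing a place.** Let $T_n$ consist of the traces of $\iota_n(S)$ and their complex conjugates, and let $k_n=\mathbb Q(T_n)$. For a place $v$ of $k_n$, let $|\cdot|_v$ extend the standard absolute value on $\mathbb Q$. Put
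$$d_v=\frac{[(k_n)_v:\mathbb Q_v]}{[k_n:\mathbb Q]},\qquad \ell_v=\max_{x\in T_n}\log^+|x|_v,\qquad h_n=\sum_vd_v\ell_v.$$
The archimedean weights $d_v$ sum to 1. For large $n$, the group $\iota_n(\Lambda)$ contains a Schottky group. By the height gap, adding to $S$ a fixed high power of each word of length at most $N$ in the generators ensures that $h_n\ge4$.

Since Λ has limit set $S^2$, there are $a,b,c\in\Lambda$ with $\mathrm{tr}[a^2,b^2]\ne2$ and $\mathrm{tr}^2c\notin\mathbb R$. Put $x_n=\mathrm{tr}\,\iota_n[a^2,b^2]-2$, $y_n=\mathrm{tr}^2\iota_n(c)$ and
$$D_n=x_n\bar x_n(y_n-\bar y_n).$$
This is nonzero for large $n$ and is a fixed integer polynomial in $T_n$. By the product formula, there is $C>0$ independent of $n$ with
$$\sum_vd_v\log^+|D_n^{-1}|_v=\sum_vd_v\log^+|D_n|_v\le Ch_n.$$

Let $L=1+\max_{\gamma\in S}\log^+|\mathrm{tr}\,\gamma|$, and let $0<\delta<1$. Discard three kinds of places:

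1. archimedean places with $\ell_v\le1$;
2. places with $\log|D_n^{-1}|_v>4C\ell_v$;
3. archimedean places with $\ell_v\le L$ that send $t_n$ within δ of $\{\pm t,\pm\bar t\}$.

Each of the first two kinds contributes at most $h_n/4$ to $h_n$. The third contributes at most $L$, which is eventually below $h_n/4$ if $h_n\to\infty$.

Suppose instead that $h_n$ is bounded. By Northcott's theorem, the degree $d$ of $t_n$ tends to infinity. The discriminant of its minimal polynomial over $\mathbb Z$ is a nonzero integer. So if $q$ conjugates of $t_n$ lie in a disc of radius δ, then
$$q(q-1)\log(1/\delta)\le d(d-1)(2h_n+\log2).$$
For a small fixed δ, the third kind therefore contributes at most $1\le h_n/4$ for large $n$.

In both cases some place $v_n$ with $\ell_{v_n}>0$ is not discarded.

**Step 2: limit representations.** Extend $|\cdot|_{v_n}$ to the abstract field $\mathbb C$. If $v_n$ is archimedean, take $|x|_{v_n}=|\sigma_nx|$ for an automorphism $\sigma_n$ of $\mathbb C$. We may assume that one of two cases holds.

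- *Case I:* all $v_n$ are archimedean and $\ell_{v_n}$ is bounded. Put $|x|_n=|x|_{v_n}$.
- *Case II:* all $v_n$ are non-archimedean, or $\ell_{v_n}\to\infty$. Put $|x|_n=|x|_{v_n}^{1/\ell_{v_n}}$.

With respect to the absolute values $|\cdot|_n$, the traces of $\iota_n(\gamma)$ and $\bar\iota_n(\gamma)$ are bounded for each γ. Also $D_n$ is bounded away from zero, and $\max_{x\in T_n}|x|_n\ge e>2$.

There are conjugates $\alpha_n=p_n\iota_np_n^{-1}$ and $\beta_n=q_n\bar\iota_nq_n^{-1}$ whose entries are bounded for each γ. To see this, conjugate the images of $a^2$ and $b^2$ to
$$U=\begin{pmatrix}x&1\\0&x^{-1}\end{pmatrix},\qquad U'=\begin{pmatrix}y&0\\z&y^{-1}\end{pmatrix}.$$
These entries are bounded because the traces are. The four matrices $1,U,U',UU'$ have coordinate determinant $\pm(\mathrm{tr}[U,U']-2)$, which is bounded away from zero. So a matrix whose trace pairings with these four are bounded is itself bounded.

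Fix a nonprincipal ultrafilter ω. The sequences $(z_n)$ with $|z_n|_n$ bounded, modulo those with $\lim_\omega|z_n|_n=0$, form a complete valued field. In Case I this field is $K=\mathbb C$, via $\lim_\omega\sigma_nz_n$. In Case II it is non-archimedean, and we let $K$ be the closed subfield generated by the limiting matrix entries.

We obtain $\alpha,\beta:\Lambda\to\mathrm{SL}_2(K)$. One of them has a trace of absolute value greater than 2, so it is unbounded. The limit of $D_n$ is nonzero. Hence $\mathrm{tr}^2\alpha(c)\ne\mathrm{tr}^2\beta(c)$, and $a^2,b^2$ have no common fixed point under either representation. So the first three hypotheses of Proposition 3.1 hold.

**Step 3: the invariant measure.** Following (1), put $s_n(g)=q_n\bar gg^{-1}p_n^{-1}$. For $h\in H$ and $\gamma\in\Lambda$,
$$s_n(gh)=s_n(g),\qquad s_n(\iota_n(\gamma)g)=\beta_n(\gamma)s_n(g)\alpha_n(\gamma)^{-1}.\tag{4}$$
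Let $\lambda_{n,g}$ be the linear form $x\otimes y\mapsto\det(s_n(g)x,y)$, scaled so that its largest coefficient has $|\cdot|_n=1$.

Let $K_0\subset K$ be a countable dense subfield containing the entries of α and β, and let $V_0=K_0^2\otimes K_0^2$. Represent each $w\in V_0$ by a bounded sequence $(w_n)$, and define
$$\Psi_n(g)=\big(|\lambda_{n,g}(w_n)|_n\big)_{w\in V_0}.$$
These maps take values in a fixed countable product of compact intervals, which contains $\mathcal N=\mathcal N(K^2\otimes K^2)$. Each is constant on cosets $gH$, and so is $m_n$-measurable. Let $\mu=\lim_\omega(\mathrm{id},\Psi_n)_*m_n$. It projects to Haar measure.

Each instance of a seminorm axiom, and the normalisation, holds for $\Psi_n(g)$ up to an error that tends to zero along ω, uniformly in $g$. So μ is carried by $G\times\mathcal N$.

The action of γ on $\mathcal N$ permutes the coordinates and renormalises, so it extends continuously to a neighbourhood of $\mathcal N$. By (4), the distance from $\Psi_n(\iota_n(\gamma)g)$ to $\gamma\Psi_n(g)$ tends to zero along ω, uniformly in $g$. Together with (3) and $\iota_n(\gamma)\to\gamma$, this shows that μ is Λ-invariant. By (3) and (4) it is also $H$-invariant.

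Proposition 3.1 now says that Case I holds, and that α and β are each conjugate in $G$ to the inclusion or its complex conjugate. So for ω-almost every $n$, we have $\ell_{v_n}\le L$ and $\sigma_nt_n$ is within δ of $\{\pm t,\pm\bar t\}$. Then $v_n$ was discarded, a contradiction. ∎

## 5. An open condition that excludes geodesic surfaces

**Theorem 5.1.** Let $M_0=\Gamma_0\backslash\mathbb H^3$ be a closed surface bundle with fibre group Λ and no geodesic surface. The inclusion has a neighbourhood $\mathcal U\subset\mathrm{Hom}(\Lambda,G)$ with the following property. If $\iota\in\mathcal U$, and $\iota(\Lambda)$ lies in a lattice Γ and has limit set $S^2$, then $\Gamma\backslash\mathbb H^3$ has no geodesic surface.

*Proof.* Otherwise there are such maps $\iota_n:\Lambda\to\Gamma_n$ converging to the inclusion, with surface sets $Y_n$. Put $X=\Lambda\backslash G$ and $X_0=\Gamma_0\backslash G$. Let $\tau\in\Gamma_0$ generate $\Gamma_0/\Lambda$. Choose a continuous $f:X\to\mathbb R$ with $f(\tau x)=f(x)+1$.

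**Step 1: a limit measure.** Map the Cayley graph of Λ into $\mathbb H^3$, equivariantly for $\iota_n$, with a fixed base point and geodesic edges. The image is connected and accumulates on all of $S^2$, so it meets every plane. Hence all the $Y_n$ meet a fixed compact set. The same argument for Λ itself shows that Lemma 2.2 applies to any sufficiently large $Q$. Take $Q$ large enough that its image in $X$ also contains $\{|f|\le1\}$.

Let $m$ be a limit of $m_n=m_{Y_n}/m_{Y_n}(Q)$. Covering $\tau^{\pm1}\overline Q$ by finitely many sets $\gamma Qh$ gives $m(\tau^{k\pm1}Q)\le C_0\,m(\tau^kQ)$ for all $k$. So, as a measure on $X$, $m$ satisfies
$$m\{|f|\le R\}\le Ce^{CR}.\tag{5}$$

**Step 2: almost invariant densities.** Let $p$ be a symmetric probability measure on $H$ with a continuous, compactly supported density that is positive at 1. Let $P$ be its averaging operator.

The space $X_0$ has no finite-volume $H$-orbit. By the equidistribution theorem of Benoist–Quint [BQ], the $p$-random walk from *every* point of $X_0$ therefore almost surely equidistributes for Haar measure.

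The function $Pf-f$ descends to a continuous function on $X_0$. Its mean is zero, because $h\mapsto\int_{X_0}(f(xh)-f(x))\,dx$ is a homomorphism $H\to\mathbb R$. By the law of large numbers for martingales with bounded increments, $f(xh_1\cdots h_T)/T\to0$ almost surely, for every $x\in X$.

Fix a compact $E\subset X$ with $m(E)>0$, and fix $\varepsilon>0$. In $L^2(X,m)$ we get
$$\langle P^T1_{\{|f|\le\varepsilon T\}},1_E\rangle\to m(E).$$
By (5), the left side is $O(\|P\|^Te^{C\varepsilon T/2})$. As ε is arbitrary, $\|P\|=1$. So $H$ has almost invariant unit vectors in $L^2(X,m)$.

Approximate these vectors in $C_c(X)$ and square their absolute values. This gives nonnegative $\rho_j\in C_c(X)$ such that the $\nu_j=\rho_jm$ are probability measures with $\|\nu_jh-\nu_j\|\to0$ for all $h\in H$.

**Step 3: local equidistribution.** Put $\nu_{j,k}=\tau^{-k}_*\nu_j$. We claim that, for every real $\psi\in C_c(X)$ of Haar integral zero,
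$$\sum_{k\in\mathbb Z}|\nu_{j,k}(\psi)|\to0.\tag{6}$$

Let $\Omega=\{\pm1\}^{\mathbb Z}$, and let $\epsilon^j\in\Omega$ record the signs of the numbers $\nu_{j,k}(\psi)$. Let $\widehat X$ be the compact quotient of $X\times\Omega$ by $(x,(\epsilon_k))\mapsto(\tau x,(\epsilon_{k-1}))$. Push $\nu_j$ to $\widehat X$ by $x\mapsto[x,\epsilon^j]$. The sum in (6) is the integral, against this measure, of the continuous function
$$\widehat\psi[x,\epsilon]=\sum_k\epsilon_k\psi(\tau^{-k}x).$$

Any limit of the pushed measures is $H$-invariant. By Ratner's theorem, it projects to Haar measure on $X_0$. Since $H$ is ergodic on $X$, its lift to $X\times\Omega$ is a product $\mathrm{Haar}\otimes\kappa$. The integral of $\widehat\psi$ against the limit is therefore $\int\psi\cdot\int\epsilon_0\,d\kappa=0$. This proves (6).

Choose $\psi_0\ge0$ in $C_c(X)$ with $\sum_k\psi_0\circ\tau^{-k}=1$, and scale Haar measure so that $\int\psi_0=1$. Then $\sum_k\nu_{j,k}(\psi_0)=1$. For all $\psi\in C_c(X)$, $h\in H$ and compact $E\subset X$,
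$$\sum_k\Big|\nu_{j,k}(\psi)-\nu_{j,k}(\psi_0)\int\psi\Big|\to0,\qquad\sum_k|\nu_{j,k}h-\nu_{j,k}|(E)\to0.$$
By the pigeonhole principle and a diagonal argument, we can choose $k_j$ with $c_j=\nu_{j,k_j}(\psi_0)>0$ such that $\nu_j'=\nu_{j,k_j}/c_j$ has two properties. First, $\nu'_j$ converges to Haar measure. Second, $|\nu'_jh-\nu'_j|(E)\to0$ for all compact $E$ and all $h$ in a countable dense set.

**Step 4: returning to the lattices.** View $\rho_j$ as a Λ-invariant function on $G$. Define
$$m_{j,n}=c_j^{-1}\tau^{-k_j}_*(\rho_jm_n),\qquad\iota_{j,n}(\gamma)=\tau^{-k_j}\iota_n(\tau^{k_j}\gamma\tau^{-k_j})\tau^{k_j}.$$

Fix $j$ and let $n\to\infty$. Then $\iota_{j,n}$ tends to the inclusion, and $m_{j,n}$ tends to the lift of $\nu_j'$. The first quantity in (3) tends to zero, since $m_n$ is $\Gamma_n$-invariant and $\rho_j$ is continuous and Λ-invariant. The upper limit of the second is at most the corresponding quantity for the lift of $\nu'_j$.

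So Theorem 4.1 applies along a sequence $n=n(j)$ growing fast enough. It shows that some $\Gamma_n$, after conjugation, contains Λ.

By the Thurston–Canary covering theorem [Can], a finite-index subgroup $\Lambda'<\Lambda$ is then the fibre group of a finite cover of $\Gamma_n\backslash\mathbb H^3$. The normaliser of $\Lambda'$ in $G$ is discrete, and it contains finite-index subgroups of both $\Gamma_n$ and $\Gamma_0$. These lattices are therefore commensurable. So $M_0$ has a geodesic surface, a contradiction. ∎

## 6. Proof of Theorem A

We need one bundle $M_0$ in each genus. The following example goes back to Jørgensen and Reid; see [Rei].

**Lemma 6.1.** For every closed orientable Σ of genus at least 2, some hyperbolic Σ-bundle has no geodesic surface.

*Proof.* The torus with one cone point of order 2 has group $\langle a,b\mid[a,b]^2\rangle$. Let $R(a,b)=(a,ba)$ and $L(a,b)=(ab,b)$. Consider the hyperbolic orbifold bundle with Anosov monodromy $R^2L^2$. Let $x,y,z,z'$ be the traces of $a,b,ab,ab^{-1}$, for chosen lifts of $a$ and $b$. They are nonzero, since these elements have infinite order.

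Invariance under the monodromy gives $\mathrm{tr}(ba^2)=\pm y$ and $\mathrm{tr}(ab^{-2})=\pm x$. These traces equal $xz-y$ and $yz'-x$, so $xz=2y$ and $yz'=2x$. We also have $z+z'=xy$ and $0=\mathrm{tr}[a,b]=x^2+y^2-zz'-2$. Hence $x^2+y^2=6$ and $x^2y^2=12$, so $x^2,y^2=3\pm\sqrt{-3}$.

The bundle and its fibre group have the same invariant trace field and quaternion algebra. By [MR, §§3.5, 3.6, 4.3], these are $k=\mathbb Q(x^2,y^2,xyz)=\mathbb Q(\sqrt{-3})$ and
$$\big(x^2(x^2-4),\,-2x^2y^2\big)_k\cong(-6\pm2\sqrt{-3},\ 2)_k.$$
This algebra is ramified at $(\sqrt{-3})$, because the first entry is a uniformiser and 2 is not a square modulo 3.

A non-elementary Fuchsian subgroup would have invariant trace field $k\cap\mathbb R=\mathbb Q$, so the algebra would be extended from $\mathbb Q$. It would then split at $(\sqrt{-3})$, where the local degree is 2. So there is no such subgroup.

Finally, map $a,b$ to generators of the dihedral group acting on the vertices of a square. This gives a four-fold cover of the fibre by a surface of genus 2, and that surface is covered by Σ. A power of the monodromy lifts to Σ. ∎

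Fix such a bundle, with monodromy ψ and fibre group $\Lambda\cong\pi_1\Sigma$. Let $\mathcal U$ be given by Theorem 5.1. Call a representation of $\pi_1\Sigma$ *good* if it lies in $\mathcal U$ after a change of marking and conjugation in $\mathrm{Isom}(\mathbb H^3)$. In both models the image of $\pi_1\Sigma$ is a nontrivial normal subgroup of the lattice, so its limit set is $S^2$. It therefore suffices to show that the representation is good with probability tending to 1.

**Proof of (a).** Similar arguments appear in [FTW]. The boundary of the curve graph is the space of ending laminations (Klarreich). Let $\psi^\pm$ be the fixed points of ψ in it.

We first show that a pseudo-Anosov class with fixed points close enough to $\psi^\pm$ has a good fibre representation. Suppose the fixed points of $\varphi_n$ tend to $\psi^\pm$. By unique ergodicity they also converge as projective measured laminations. The fibre representation of $\varphi_n$ is the limit, as $k\to\infty$, of the quasi-Fuchsian groups $QF(\varphi_n^{-k}Z,\varphi_n^kZ)$ [McM, Ch. 3]. By a diagonal argument it is enough to consider groups $QF(Z_n^-,Z_n^+)$ with $Z_n^\pm\to\psi^\pm$ in Thurston's compactification.

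These groups subconverge, by the double limit theorem. By continuity of length [Bro], every limit has ending laminations $\psi^\pm$. The ending lamination theorem [BCM] identifies it with Λ, as required.

Fix a vertex $o$ of the curve graph. By [MT], $w_no$ converges almost surely to a boundary point, with a non-atomic stationary law ν. The support of ν is Mod(Σ)-invariant, so it contains $\psi^\pm$.

Choose small open neighbourhoods $O^\pm$ of $\psi^\pm$, in the union of the graph and its boundary, with ν-null frontiers. Suppose $wo\in O^+$ and $w^{-1}o\in O^-$. Then $d(o,wo)$ is large, while the Gromov product of $wo$ and $w^{-1}o$ is bounded. So $w$ is pseudo-Anosov with fixed points near $\psi^\pm$, and its representation is good.

Write $w_n=s_1\cdots s_n$. Let $E_i$ be the event that the conjugate $s_{i+1}\cdots s_ns_1\cdots s_i$ satisfies these two conditions. For $k\le i\le n-k$, let $E_i^k$ be the event
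$$s_{i+1}\cdots s_{i+k}\,o\in O^+\quad\text{and}\quad s_i^{-1}\cdots s_{i-k+1}^{-1}\,o\in O^-.$$

Put $p=\nu(O^+)\nu(O^-)/2>0$. Given $\varepsilon>0$, almost sure convergence provides $k$ such that $\Pr(E_i^k)\ge p$ and $\Pr(E_i^k\setminus E_i)\le\varepsilon$ for all $n\ge2k$. By the law of large numbers, at least $pn/2$ of the $E_i^k$ occur, with probability tending to 1. By Markov's inequality, the probability that no $E_i$ occurs is then at most $2\varepsilon/p+o(1)$. As ε is arbitrary, this proves (a). ∎

**Proof of (b).** Here, and only here, we use the geometric limits constructed by Feller, Sisto and Viaggi [FSV, Theorem 5 and §8]. We need the following form of their result, in which the position of the region comes from their construction.

> Fix a pseudo-Anosov class ψ, a compact product region $\Sigma\times[0,1]$ in the infinite cyclic cover of its mapping torus, and $\varepsilon>0$. With probability tending to 1, the Heegaard splitting of $w_n$ is hyperbolic and contains a $(1+\varepsilon)$-bilipschitz copy of this region, parallel to the Heegaard surface.

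As the regions exhaust the cover and $\varepsilon\to0$, the holonomies of such copies converge to the inclusion of Λ, up to conjugacy. So for one fixed large region and one small ε, the surjection from $\pi_1\Sigma$ onto the lattice is good. ∎

## 7. Proof of Theorem B

Let $\mathfrak r=i\,\mathfrak{sl}_2(\mathbb R)$, with any norm. Fix $r_0$ such that $v\mapsto\exp(v)H$ embeds the ball $|v|\le r_0$. For a surface set $Y$ and $y\in Y$, put
$$\Pi(y)=\{v\in\mathfrak r\setminus\{0\}:y\exp v\in Y\},\qquad N(y,r)=\#\{v\in\Pi(y):|v|\le r\}.$$
Thus $N(y,r)$ counts nearby sheets, and $\Pi(yh)=\mathrm{Ad}(h^{-1})\Pi(y)$. The next lemma says that sheets do not cluster. It is a soft relative of the isolation estimates of Mohammadi and Oh.

**Lemma 7.1.** For each $k\ge3$ there is $\varepsilon>0$ such that, for every lattice Γ and every surface set $Y$,
$$\int_{\Gamma\backslash Y}\frac{N(y,\varepsilon)}{\max(1,N(y,r_0))}\,dy\le\frac1{k-2},$$
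where $dy$ is $m_Y$ normalised to a probability measure.

*Proof.* Take hyperbolic elements $h_1,\dots,h_k\in H$ with all fixed points distinct. The maps $\mathrm{Ad}(h_i^{-1})$ have distinct attracting points in $\mathbb P(\mathfrak r)$. Their repelling lines are distinct tangents to a conic, so no three are concurrent. After replacing the $h_i$ by high powers, we therefore find disjoint cones $O_i\subset\mathfrak r\setminus\{0\}$ such that each $v\ne0$ satisfies $\mathrm{Ad}(h_i^{-1})v\in O_i$ for at least $k-2$ indices.

Let $L=\max_i\|\mathrm{Ad}\,h_i^{\pm1}\|$ and $\varepsilon=r_0/L^2$. Let $N_i(y)$ count the $v\in\Pi(y)\cap O_i$ with $|v|\le L\varepsilon$. Then
$$(k-2)N(y,\varepsilon)\le\sum_iN_i(yh_i),\qquad N(yh_i,L\varepsilon)\le N(y,r_0).$$
By invariance of $dy$, the integral in the statement is at most
$$\frac1{k-2}\int\frac{\sum_iN_i(y)}{\max(1,N(y,L\varepsilon))}\,dy\le\frac1{k-2}.\qquad∎$$

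**Proposition 7.2.** Let $M_n=\Gamma_n\backslash\mathbb H^3$ be Dehn fillings of a nonempty set of cusps of $M=\Lambda\backslash\mathbb H^3$, with all filling slopes tending to infinity. Then, for large $n$, the total area of the geodesic surfaces of $M_n$ is bounded independently of $n$.

*Proof.* By Thurston's Dehn filling theorem, we may assume that the surjections $\iota_n:\Lambda\to\Gamma_n$ converge to the inclusion, and that $\Gamma_n\to\Lambda$ geometrically. Suppose that, along a subsequence, there are surface sets with $\mathrm{vol}(\Gamma_n\backslash Y_n)\to\infty$.

Fix a thick–thin constant so small that the unit neighbourhoods of the thin components are disjoint tubes and cusps. The thick parts have bounded diameter. So one relatively compact open set $Q\subset G$ covers all frames over the thick parts of $M$ and of the $M_n$. No plane lies in a tube or a horoball, so Lemma 2.2 applies to $Q$. Put $b_n=m_{Y_n}(Q)$.

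In a geodesic surface, each component lying over the thin part is the quotient of a convex subset of $\mathbb H^2$ by a trivial or cyclic group. Its area is at most its boundary length, which is at most the area of its outer unit collar. These collars are disjoint and lie over the thick part. Hence
$$\mathrm{vol}(\Gamma_n\backslash Y_n)\le2b_n,$$
and $b_n\to\infty$. Let $m$ be a limit of $m_{Y_n}/b_n$. By geometric convergence, it defines a finite measure on $\Lambda\backslash G$.

Suppose $m(g_0H)>0$ for some $g_0$. Then there is $c>0$ such that each neighbourhood of $g_0$ meets at least $cb_n$ cosets of $Y_n$, for large $n$. On the other hand, a fixed compact set meets $O(b_n)$ cosets.

On each of the cosets very close to $g_0$, take a ball of a fixed small radius centred near $g_0$. By geometric convergence, these balls embed disjointly in $\Gamma_n\backslash Y_n$. They fill a definite proportion of its volume. At their points, $N(y,\varepsilon)\ge cb_n-1$ and $N(y,r_0)=O(b_n)$. This holds for every ε once $n$ is large, with constants independent of ε, contradicting Lemma 7.1.

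So $m$ gives zero mass to every $H$-orbit. By Ratner's theorem it is a Haar measure. Theorem 4.1 then makes $\iota_n$ conjugate to the inclusion. This is impossible, because $\iota_n$ kills the filling slopes. ∎

*Proof of Theorem B.* Suppose there are non-arithmetic manifolds of volume at most $V$ whose total areas tend to infinity. Each total is finite by [BFMS], so we may take the manifolds to be pairwise distinct. By the Jørgensen–Thurston theorem, a subsequence consists of fillings as in Proposition 7.2. This is a contradiction. ∎

## 8. Proofs of Theorem C and Corollary D

We use Maurin's theorem [Mau]. It states that an irreducible curve in $\mathbb G_m^d$ over $\overline{\mathbb Q}$ that lies in no proper algebraic subgroup meets the union of the algebraic subgroups of codimension 2 in a finite set.

**Lemma 8.1.** If $\mathrm{tr}\,\gamma$ is real at the holonomy characters of infinitely many fillings of the chosen cusp, then it is constant on $\mathcal C$.

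*Proof.* Let $u,v$ be the logarithmic holonomies of a peripheral basis. At a long filling $p/q$ they are small and satisfy $pu+qv=2\pi i$. The core geodesic has positive length, so $(\mathrm{Re}\,u,\mathrm{Re}\,v)$ is a nonzero vector orthogonal to $(p,q)$. Therefore:

(∗) If $\mathrm{Re}(au+bv)=0$ at two different long fillings, with $a,b\in\mathbb Z$, then $a=b=0$.

Suppose the trace is not constant. Then $\chi(\gamma)=\chi'(\gamma)$ defines a curve in $\mathcal C\times\overline{\mathcal C}$, which contains the pairs $(\chi,\bar\chi)$ from our fillings. So infinitely many of the points $(e^u,e^v,e^{\bar u},e^{\bar v})$ lie on one irreducible curve over $\overline{\mathbb Q}$. Each satisfies $x_1^px_2^q=x_3^px_4^q=1$.

By Maurin's theorem, and since $u,v\to0$, a fixed nontrivial integer relation $au+bv+c\bar u+d\bar v=0$ holds infinitely often. By (∗), $c=-a$ and $d=-b$. So $au+bv$ is real. After changing the peripheral basis, we may assume $u$ is real at infinitely many of the fillings. There $q\,\mathrm{Im}\,v=2\pi$, so $q\neq0$ and $\mathrm{Im}\,v\ne0$.

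The points $(e^u,e^v,e^{\bar v})$ also lie on a curve. They satisfy the independent relations $x_1^px_2^q=x_1^px_3^q=1$. Maurin's theorem gives a nontrivial relation $au+bv+c\bar v=0$ infinitely often. Its imaginary part gives $b=c$. Then (∗) gives $a=b=0$, a contradiction. ∎

*Proof of Theorem C.* It suffices to prove the count along a subsequence of any sequence of distinct slopes. We keep the notation of Proposition 7.2, and now regard planes as unoriented.

Let $\mathcal P_n$ be the set of planes covering geodesic surfaces of $M_n$. By Proposition 7.2 and geometric convergence, boundedly many of them meet any given compact set. So along a subsequence, $\mathcal P_n$ converges to a locally finite Λ-invariant set $\mathcal P$. Each $P\in\mathcal P$ is the limit of a cluster of boundedly many planes of $\mathcal P_n$.

Every plane meets the preimage of the thick part, so $\mathcal P$ has finitely many Λ-orbits. By Ratner's theorem, each orbit covers a geodesic surface of $M$.

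Let $P\in\mathcal P$, and let Δ be its stabiliser in Λ, which is finitely generated. For large $n$, the group $\iota_n(\Delta)$ permutes the cluster of $P$. So there is a fixed finite-index subgroup $\Delta'<\Delta$ whose image preserves each plane of the cluster together with its sides. The traces of $\iota_n(\Delta')$ are real. By Lemma 8.1, the traces of $\Delta'$ are constant on $\mathcal C$, and hence so are those of Δ. Thus $P$ is rigid.

Conversely, let $P$ cover a rigid surface. Then $\iota_n|_\Delta$ is conjugation by elements $c_n\to1$, and $c_nP\in\mathcal P_n$. So $P\in\mathcal P$. Its cluster is exactly $\{c_nP\}$, because $\iota_n(\Delta')$ preserves only one plane.

It follows that $M$ has finitely many rigid surfaces. For large $n$, the assignment $P\mapsto c_nP$ maps them onto the geodesic surfaces of $M_n$, since each of those meets the thick part.

It remains to prove injectivity. Suppose $\gamma_nc_nP=c_n'P'$ with $\gamma_n\in\Gamma_n$, for infinitely many $n$. Fix $x\in P'$. The injectivity radius of $M_n$ at $\gamma_n^{-1}c'_nx\in c_nP$ is bounded below. So after multiplying $\gamma_n$ on the right by an element of $c_n\Delta c_n^{-1}$, this point lies in a fixed compact set. Then $\gamma_n$ subconverges to some $\gamma\in\Lambda$ with $\gamma P=P'$. So $P$ and $P'$ cover the same surface. ∎

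*Proof of Corollary D.* (1) If $M$ has one cusp, every nontrivial peripheral element has nonconstant trace on $\mathcal C$. So rigid surfaces are closed, and $k=0$ when there is no closed geodesic surface.

For the figure-eight knot, $\mathcal C$ contains all irreducible characters, including that of a finite binary dihedral representation. A constant trace therefore has absolute value at most 2. So no surface is rigid, and again $k=0$.

(2) Up to mirror image, the twist knot complements are fillings of one cusp of the Whitehead link complement. By Theorem C, all but finitely many of them contain the same number $k$ of geodesic surfaces. By [LP1], infinitely many contain exactly one. So $k=1$. ∎

## References

- [BCM] J. Brock, R. Canary, Y. Minsky, *The classification of Kleinian surface groups, II*, Ann. of Math. 176 (2012).
- [BFMS] U. Bader, D. Fisher, N. Miller, M. Stover, *Arithmeticity, superrigidity, and totally geodesic submanifolds*, Ann. of Math. 193 (2021).
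- [BQ] Y. Benoist, J.-F. Quint, *Stationary measures and invariant subsets of homogeneous spaces (III)*, Ann. of Math. 178 (2013).
- [Br] E. Breuillard, *A height gap theorem for finite subsets of $GL_d(\overline{\mathbb Q})$ and nonamenable subgroups*, Ann. of Math. 174 (2011).
- [Bro] J. Brock, *Continuity of Thurston's length function*, Geom. Funct. Anal. 10 (2000).
- [Cal] D. Calegari, *Real places and torus bundles*, Geom. Dedicata 118 (2006).
- [Can] R. Canary, *A covering theorem for hyperbolic 3-manifolds and its applications*, Topology 35 (1996).
- [DeB] J. DeBlois, *Totally geodesic surfaces and homology*, arXiv:math/0601561.
- [DT] N. Dunfield, W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).
- [FSV] P. Feller, A. Sisto, G. Viaggi, *Uniform models and short curves for random 3-manifolds*, arXiv:1910.09486.
- [FTW] D. Futer, S. Taylor, W. Worden, *Random veering triangulations are not geometric*, arXiv:1808.05586.
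- [LM] E. Lindenstrauss, A. Mohammadi, *Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$*, Invent. Math. 231 (2023).
- [LP1] K. Le, R. Palmer, *Totally geodesic surfaces in twist knot complements*, arXiv:2009.04637.
- [LP2] K. Le, R. Palmer, *Geodesic surfaces in the complement of knots with small crossing number*, arXiv:2207.14792.
- [Mah] J. Maher, *Random Heegaard splittings*, J. Topol. 3 (2010).
- [Mau] G. Maurin, *Courbes algébriques et équations multiplicatives*, Math. Ann. 341 (2008).
- [McM] C. McMullen, *Renormalization and 3-Manifolds which Fiber over the Circle*, Princeton, 1996.
- [Mi] N. Miller, *Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds*, arXiv:2610.23594.
- [MM] G. Margulis, A. Mohammadi, *Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces*, Ergodic Theory Dynam. Systems 42 (2022).
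- [MR] C. Maclachlan, A. Reid, *The Arithmetic of Hyperbolic 3-Manifolds*, Springer, 2003.
- [MT] J. Maher, G. Tiozzo, *Random walks on weakly hyperbolic groups*, J. Reine Angew. Math. 742 (2018).
- [Ra] M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991); *Raghunathan's topological conjecture and distributions of unipotent flows*, Duke Math. J. 63 (1991).
- [Ree] M. Rees, *Checking ergodicity of some geodesic flows with infinite Gibbs measure*, Ergodic Theory Dynam. Systems 1 (1981).
- [Rei] A. Reid, *A non-Haken hyperbolic 3-manifold covered by a surface bundle*, Pacific J. Math. 167 (1995).
- [Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
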